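\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Lines on Fano manifolds of large pseudoindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the index of an $n$-dimensional complex Fano manifold equals its pseudoindex $\iota$ whenever $2\iota\ge n+2$ and $\iota\ge (n-\iota)^2$. It follows that the Fano manifolds of pseudoindex $n-1$ are the del Pezzo manifolds for $n\ge4$, and that those of pseudoindex $n-2$ are the Mukai manifolds for $n\ge 6$. Both bounds on $n$ are sharp. Using families of rational curves with two marked points, we show that every component of the space of rational curves of degree at most $n+1$ covers the manifold, and that all of these curves have the same degree. The statement on the index then follows from a recent theorem of Beraldo.
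\end{abstract}

\maketitle

\section{Introduction}

A \emph{Fano manifold} is a smooth complex projective variety $X$ with $-K_X$ ample. Two integers measure how positive $-K_X$ is. The \emph{index} $r_X$ is the largest integer dividing $-K_X$ in $\Pic X$, and the \emph{pseudoindex} $\iota_X$ is the smallest value of $-K_X\cdot C$ on a rational curve $C\subset X$. The index divides the pseudoindex, and $\iota_X\le n+1$ by Mori \cite{Mo}, where $n=\dim X$.

Fano manifolds of large index are well understood. By Kobayashi--Ochiai \cite{KO}, index $n+1$ characterizes $\PP^n$ and index $n$ characterizes the quadric. Those of index $n-1$, the \emph{del Pezzo manifolds}, were classified by Fujita \cite{Fu}. Those of index $n-2$, the \emph{Mukai manifolds}, were classified by Mukai \cite{Mu} and Mella \cite{Me}.

It is the pseudoindex, however, which Mori theory controls, and much less is known about it. Cho--Miyaoka--Shepherd-Barron \cite{CMSB} proved that $\iota_X=n+1$ characterizes $\PP^n$ (see also Kebekus \cite{Ke}). Miyaoka \cite{Mi} and Dedieu--H\"oring \cite{DH} proved that $\iota_X=n$ characterizes the quadric. Wi\'sniewski \cite{Wi1} showed that $X$ has Picard number one if $2\iota_X>n+2$. A basic open problem asks whether $r_X=\iota_X$ for every Fano manifold of Picard number one \cite[Problem~V.1.13]{Ko}. Writing $-K_X=r_XH$, this asks for a \emph{line}, that is, a rational curve with $H\cdot C=1$. For threefolds the answer is yes, by Shokurov \cite{Sh}. To our knowledge, in higher dimension the problem has remained open already for $\iota_X=n-1$.

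In this paper we solve it when $n-\iota_X$ is at most about $\sqrt n$, and so obtain the next two cases of the classification by pseudoindex.

The proofs rest on one property of rational curves with two marked points. The log canonical bundle of such a curve is trivial, so the tangent lines at the two marked points are dual. In a complete family in which the first point is held fixed in $X$, the tangent line at the first point is negative, and the tangent line at the second point is therefore positive. We apply this once to the normal bundle of a subvariety of $X$, and once to the normal bundle of a boundary divisor in a space of stable maps.

\subsection{Covering families}

The \emph{degree} of a curve will always mean its anticanonical degree. We call a rational curve \emph{short} if its degree is at most $n+1$. By bend-and-break, every rational curve is numerically a sum of short ones.

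Short curves through a general point are unobstructed, and most of the known techniques apply only to them. To control the degrees of all rational curves one must also understand the short curves which are confined to a proper subvariety, possibly very singular. Our first result is that they never fill a component of the parameter space. Our hypothesis is
\begin{equation}\label{e:hyp}
2\iota_X\ge n+2\qquad\text{and}\qquad \iota_X\ge (n-\iota_X)^2 .
\end{equation}

\begin{theorem}[Theorem~\ref{t:cover}]\label{t:A}
Let $X$ be a Fano manifold satisfying \eqref{e:hyp}. Then every irreducible component of the space of short curves covers $X$. In particular every component has the expected dimension.
\end{theorem}

For hypersurfaces, a statement of this kind is predicted by the conjecture of Debarre and de Jong (see \cite{BR}). Theorem~\ref{t:A} makes no reference to a projective embedding.

\subsection{Comparison of degrees}

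Next we compare two covering families. We glue one curve from each, smooth the union, and mark two points on the result. If the two degrees were different, the curves through two fixed points could break in two different ways. This would give two disjoint divisors of positive self-intersection, which the Hodge index theorem forbids.

\begin{theorem}[Corollary~\ref{c:div}]\label{t:B}
Let $X$ be a Fano manifold satisfying \eqref{e:hyp}. Then the degree of every rational curve on $X$ is a multiple of $\iota_X$.
\end{theorem}

Degenerating conics through two points is a classical device; it is used, for instance, in \cite{Mi} and \cite{MP}. What we add is the comparison of the two possible orders of the components, by means of the involution which exchanges the marked points.

\subsection{The index and the classification}

Theorems~\ref{t:A} and~\ref{t:B} use only classical tools. To pass from curves to line bundles we need one more input, namely that $H_2(X,\ZZ)$ is generated by rational curves. This follows from a recent preprint of Beraldo \cite{Be}, and is recalled as Theorem~\ref{t:Be}. By itself it shows that $r_X$ is the greatest common divisor of the degrees of the short curves. For $\iota_X=n-1$, say, it leaves open the possibility of short curves of degrees $n-1$ and $n$ on a manifold of index one. Theorem~\ref{t:B} rules this out.

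\begin{theorem}[Theorem~\ref{t:index}]\label{t:C}
Let $X$ be a Fano manifold satisfying \eqref{e:hyp}. Then $r_X=\iota_X$, and $X$ is covered by lines.
\end{theorem}

\begin{theorem}[Corollary~\ref{c:class}]\label{t:D}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\item If $n\ge4$, then $\iota_X=n-1$ if and only if $X$ is a del Pezzo manifold.
\item If $n\ge6$, then $\iota_X=n-2$ if and only if $X$ is a Mukai manifold.
\end{enumerate}
\end{theorem}

The bounds on $n$ in Theorem~\ref{t:D} are sharp, and the first inequality in \eqref{e:hyp} cannot be dropped. We do not know whether the second is needed. The existence of lines for Picard number one and small pseudoindex is not addressed here.

\subsection{Plan of paper}

In Section~\ref{s:setup} we fix notation and prove the positivity statement for two-pointed curves. In Section~\ref{s:normal} we attach an integer, the normal degree, to a family of curves which does not cover $X$, and bound it from above and from below. Section~\ref{s:cover} plays the two bounds against each other to prove Theorem~\ref{t:A}. In Section~\ref{s:deg} we study stable maps with two marked points and prove Theorem~\ref{t:B}. Theorems~\ref{t:C} and~\ref{t:D} are deduced in Section~\ref{s:index}. Section~\ref{s:ex} contains examples and a comparison with known results.

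\section{Setup and two-pointed curves}\label{s:setup}

In this section we collect the facts on rational curves which are used later.

\subsection{Setup}

We work over $\CC$. Let $X$ be a Fano manifold of dimension $n$. Write
\[
A=-K_X,\qquad \iota=\iota_X,\qquad c=n+1-\iota\ge0 .
\]
Rational curves are irreducible and reduced. The following is in force through Section~\ref{s:index}.

\begin{assumption}\label{a:half}
We have $2\iota\ge n+2$. Equivalently, $\iota\ge c+1$.
\end{assumption}

A short curve then has degree less than $2\iota$, so it cannot degenerate to a reducible or nonreduced cycle. Likewise, a nonconstant map $\PP^1\to X$ of degree less than $2\iota$ is birational onto its image. Let $\Hom^s\subset\Hom(\PP^1,X)$ be the scheme of nonconstant maps of degree at most $n+1$, and let $M$ be the normalized space of short curves. Recall that $f\colon\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. We use the following standard facts.

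\begin{itemize}
\item[(F1)] The space $M$ is normal, projective, and finite over the Chow variety. It carries a universal $\PP^1$-bundle $\pi\colon U\to M$ with an evaluation map $\ev\colon U\to X$. The normalization of $\Hom^s$ is a principal $\Aut(\PP^1,0)$-bundle over $U$. A component of $M$ parametrizing curves of degree $d$ has dimension at least $n+d-3$ \cite[II.1.2, II.2.11--II.2.15]{Ko}.
\item[(F2)] There is a dense open set $X^\circ\subset X$ such that every short curve meeting $X^\circ$ is free. At a free map, the scheme $\Hom^s$ and the morphism $\ev_0\colon f\mapsto f(0)$ are smooth \cite[II.3.5, II.3.11]{Ko}.
\item[(F3)] A rational curve of degree at least $n+2$ through two given points is numerically equivalent to a connected effective cycle of rational curves which passes through both points and is reducible or nonreduced \cite{Mo}, \cite[Proposition~3.2]{De}.
\item[(F4)] The manifold $X$ is rationally connected \cite{Ca, KMM} and simply connected \cite[Corollary~4.18]{De}.
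\end{itemize}

\begin{lemma}\label{l:chains}
Every rational curve is numerically equivalent to a sum of short curves. Any two points of $X$ are joined by a chain of short curves.
\end{lemma}

\begin{proof}
The components of the cycle in (F3) have smaller degree than the original curve. Induction on the degree gives the first statement. It also shows that two points on a rational curve are joined by a chain of short curves. The second statement now follows from (F4).
\end{proof}

\begin{definition}
A \emph{family} is an irreducible closed subvariety $F\subset M$. We write $U_F=\pi^{-1}(F)$ and $\Loc(F)=\ev(U_F)$. The family is \emph{covering} if $\Loc(F)=X$. We set
\[
\kappa(F)=\dim F+2-\dim\Loc(F).
\]
\end{definition}

The spaces $U^2=U\times_MU$ and $U_F^2=U_F\times_FU_F$ parametrize short curves with two marked points. We denote their evaluation maps by $\ev_1$ and $\ev_2$.

\subsection{Fixing one marked point}

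\begin{lemma}\label{l:ruled}
Let $\Sigma\to B$ be a $\PP^1$-bundle over a smooth projective curve, and let $f\colon\Sigma\to X$ have degree $d>0$ on the fibers. Let $\tau\ne\sigma$ be two sections, and suppose that $f(\tau)$ is a point. Put $h=f^*A\cdot\sigma$.
\begin{enumerate}
\item If $\cL$ is a line bundle of degree $k$ on the fibers and $\cL\cdot\tau=0$, then $\cL\cdot\sigma=kh/d$.
\item We have $\deg T_{\Sigma/B}|_\sigma\ge h/d$.
\item If $h=0$, then $f(\Sigma)$ is a curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be the class of a fiber and let $\xi=f^*A/d$. Then $\xi\cdot\varphi=1$, $\xi\cdot\tau=0$ and $\varphi\cdot\tau=1$. So $\xi$ and $\varphi$ are a basis for the rational divisor classes on $\Sigma$ modulo numerical equivalence. In (1) we find $\cL\equiv k\xi$, which gives the claim.

Similarly $\sigma\equiv \xi+t\varphi$, where $t=\sigma\cdot\tau\ge0$. Hence
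\[
h/d=\xi^2+t,\qquad \deg T_{\Sigma/B}|_\sigma=\sigma^2=\xi^2+2t=h/d+t .
\]
This proves (2). Since $\xi$ is nef, $h=0$ forces $\xi^2=0$. As $A$ is ample, this proves (3).
\end{proof}

The next lemma is well known. Its second part is the estimate behind the Ionescu--Wi\'sniewski inequality \cite{Wi2}.

\begin{lemma}\label{l:dim}
Let $F$ be a family.
\begin{enumerate}
\item The fiber of $(\ev_1,\ev_2)\colon U^2\to X\times X$ over $(x,y)$ is finite if $x\neq y$.
\item We have $\dim F+2\le2\dim\Loc(F)$.
\item Every irreducible component of a fiber of $\ev_1\colon U^2\to X$ has dimension at least $n-c$. Every irreducible component of a fiber of $\ev_1\colon U_F^2\to \Loc(F)$ has dimension at least $\kappa(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the fiber in (1), which is projective, contains an irreducible curve. Let $B$ be its normalization. By Lemma~\ref{l:ruled}(3), all the short curves parametrized by $B$ have the same image. Then $B\to M$ is constant by (F1). The marked points are constant as well, since $x$ and $y$ have finitely many preimages in a fiber of $\pi$. This is a contradiction.

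The variety $U_F^2$ is irreducible of dimension $\dim F+2$. By (1) it is generically finite over its image in $\Loc(F)\times\Loc(F)$, which gives (2). By (F1), every component of $U^2$ has dimension at least $n+\iota-1=2n-c$. So (3) follows from the theorem on the dimension of fibers.
\end{proof}

\section{The normal degree of a family}\label{s:normal}

In this section we consider a family $F$ which is not covering, and study the degree of the normal bundle of $\Loc(F)$ on a general member of $F$. We make no assumption on the singularities of $\Loc(F)$, and every member of $F$ may pass through them.

\subsection{Definition}

Let $Y\subsetneq X$ be an irreducible subvariety of codimension $a$. Over the smooth locus $Y_{\rm sm}$, the determinant $\det N_Y^\vee$ of the conormal bundle is a line subbundle of $\Omega_X^a$.

Let $\Sigma$ be a smooth irreducible variety, and let $f\colon \Sigma\to Y$ be a morphism whose image meets $Y_{\rm sm}$. Define
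\[
\cL_f\subset f^*\Omega^a_X
\]
to be the sheaf of sections which lie in $f^*\det N_Y^\vee$ over $f^{-1}(Y_{\rm sm})$. This is a saturated subsheaf of rank one of a vector bundle on a smooth variety. It is therefore a line bundle, and it is a subbundle outside a closed set of codimension at least two. If $\Sigma$ is a $\PP^1$-bundle, then a general fiber $\ell$ misses that closed set, and
\begin{equation}\label{e:restrict}
\cL_f|_\ell=\cL_{f|_\ell}.
\end{equation}

For $f\colon\PP^1\to Y$ of degree $d$, let $E_f\subset f^*T_X$ be the subbundle which agrees with $f^*T_Y$ over $f^{-1}(Y_{\rm sm})$. Then $\cL_f$ is dual to $\det(f^*T_X/E_f)$. We put
\begin{equation}\label{e:nu}
\nu(f)=-\deg\cL_f=d-\deg E_f .
\end{equation}

\begin{definition}
Let $F$ be a family with $Y=\Loc(F)\ne X$. Applying \eqref{e:restrict} to the universal curve over the smooth locus of $F$, we obtain a dense open set $F^\circ\subset F$ on which $\nu$ is defined and constant. We call this constant the \emph{normal degree} of $F$, and denote it by $\nu(F)$.
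\end{definition}

\subsection{An upper bound}

Let $W\subset U$ be an irreducible closed subvariety. Let $P_W\subset\Hom^s$ be the reduced image of its preimage in the normalization of $\Hom^s$. Thus $P_W$ consists of the parametrizations of the pointed curves in $W$ for which $0$ is the marked point. It is irreducible of dimension $\dim W+2$, and $\ev_0(P_W)=\ev(W)$.

\begin{lemma}\label{l:generate}
Let $Y=\Loc(\pi(W))$ and let $f\in P_W$ be general. If $Y=X$, set $E_f=f^*T_X$. Then the tangent space $T_fP_W\subset H^0(f^*T_X)$ is contained in $H^0(E_f)$, and it generates $E_f$ at a general point of $\PP^1$.
\end{lemma}

\begin{proof}
The evaluation map $P_W\times\PP^1\to X$ factors through $Y$, which gives the containment. It dominates $Y$, so its differential at a general point $(f,t)$ maps onto $T_{f(t)}Y$. The group $\Aut(\PP^1,0)$ preserves $P_W$ and is transitive on $\PP^1\setminus\{0\}$. So the image of $T_t\PP^1$ is contained in the image of $T_fP_W$, and the latter is all of $T_{f(t)}Y$.
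\end{proof}

\begin{proposition}\label{p:upper}
Suppose that $F=\pi(W)$ is not covering, and let $d$ be the degree of its members. Then
\[
\nu(F)\le d-2-\bigl(\dim W-\dim\ev(W)\bigr).
\]
\end{proposition}

\begin{proof}
Let $f\in P_W$ be general. By Lemma~\ref{l:generate}, the bundle $E_f$ has no summand of negative degree. Hence $\deg E_f=h^0(E_f(-1))$. The sections in $T_fP_W$ which vanish at $0$ form the kernel of the differential of $\ev_0\colon P_W\to\ev(W)$. This kernel has dimension at least $\dim W+2-\dim\ev(W)$, and it is contained in $H^0(E_f(-1))$. Now apply \eqref{e:nu}.
\end{proof}

\subsection{A lower bound}

\begin{definition}
An irreducible subvariety $Y\subsetneq X$ is \emph{spanned} if, for general $z\in Y$, the normal space $T_zX/T_zY$ is spanned by the images of the vectors $f'(0)$, where $f\in\Hom^s$ and $f(0)=z$.
\end{definition}

\begin{proposition}\label{p:lower}
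Let $F$ be a family such that $Y=\Loc(F)$ has codimension $a\ge1$. If $Y$ is spanned and $\kappa(F)>ac$, then $\nu(F)>0$.
\end{proposition}

\begin{proof}
We first construct a complete curve in $Y$ whose points are all joined by short curves to each of $a+1$ fixed points.

Let $v_0\in U_F^2$ be general, and put $x_0=\ev_1(v_0)$ and $z=\ev_2(v_0)$. Then $v_0$ lies over $F^\circ$, the points $x_0$ and $z$ are distinct smooth points of $Y$, and $z$ is general in $Y$. Since $Y$ is spanned, there are $v_1,\dots,v_a\in U^2$ with $\ev_2(v_i)=z$ whose tangent vectors at the second marked point give a basis of $T_zX/T_zY$. We choose their first marked points so that $x_i=\ev_1(v_i)$ is different from $z$.

Let $V_0$ be the fiber of $\ev_1\colon U_F^2\to Y$ over $x_0$. For $1\le i\le a$, let $V_i$ be the fiber of $\ev_1\colon U^2\to X$ over $x_i$. Using the maps $\ev_2$, form the projective scheme
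\[
V=V_0\times_XV_1\times_X\dots\times_XV_a .
\]
It contains the point $v=(v_0,\dots,v_a)$. Because $X$ is smooth, $V$ is locally cut out of $\prod_i V_i$ by $an$ equations. By Lemma~\ref{l:dim}(3),
\[
\dim_vV\ge\kappa(F)+a(n-c)-an=\kappa(F)-ac\ge1 .
\]
Let $B$ be the normalization of an irreducible projective curve in $V$ through $v$, and let $b\in B$ lie over $v$.

For $0\le i\le a$ we obtain a $\PP^1$-bundle $\Sigma_i\to B$, a map $f_i\colon\Sigma_i\to X$ of some degree $d_i>0$ on the fibers, and two sections $\tau_i\neq\sigma_i$. The section $\tau_i$ is contracted to $x_i$. The sections $\sigma_i$ all induce the same map $g\colon B\to Y$, and $g(b)=z$. By Lemma~\ref{l:dim}(1), the map $g$ is not constant. So $h=\deg g^*A$ is positive.

We now compare degrees on $B$. For $1\le i\le a$, let $T_i$ be the restriction of $T_{\Sigma_i/B}$ to $\sigma_i\cong B$. By Lemma~\ref{l:ruled}(2),
\begin{equation}\label{e:Ti}
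\deg T_i\ge h/d_i>0 .
\end{equation}
The map $f_0$ factors through $Y$. Put $\cL=\cL_{f_0}$. Since $x_0\in Y_{\rm sm}$, the restriction of $\cL$ to $\tau_0$ is trivial. A general fiber of $\Sigma_0$ belongs to $F^\circ$, because the fiber over $b$ does. So $\cL$ has degree $-\nu(F)$ on the fibers, by \eqref{e:restrict}. By Lemma~\ref{l:ruled}(1),
\begin{equation}\label{e:L}
\deg\cL|_{\sigma_0}=-\nu(F)\,h/d_0 .
\end{equation}

The differential of $f_i$ gives a map $T_i\to g^*T_X$. Taking the exterior product of these maps and dualizing, we get a map of line bundles on $B$,
\[
\cL|_{\sigma_0}\longrightarrow g^*\Omega_X^a\longrightarrow(T_1\otimes\dots\otimes T_a)^\vee .
\]
The fiber of the source at $b$ is $\det (T_zX/T_zY)^\vee$. So the map is nonzero at $b$, by the choice of $v_1,\dots,v_a$. From \eqref{e:Ti} and \eqref{e:L} we conclude that
\[
\nu(F)\,h/d_0\ge\sum_{i=1}^a\deg T_i>0 .\qedhere
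\]
\end{proof}

\begin{remark}
The curves $v_1,\dots,v_a$ are not required to be free, and the points $x_i$ are not required to be general. The scheme $V$ is nonempty by construction, and its dimension is bounded using only the smoothness of $X$.
\end{remark}

\section{Covering families}\label{s:cover}

In this section we prove Theorem~\ref{t:A}. The locus of a component of $M$ is not known in advance to be spanned. We will replace it with another subvariety, to which the following criterion applies. The proof uses the familiar description of the tangent spaces to the variety of minimal rational tangents \cite{Hw}.

\begin{lemma}\label{l:spanned}
Let $Y\subsetneq X$ be irreducible, and let $W$ be an irreducible component of $\ev^{-1}(Y)\subset U$. If $\pi(W)$ is covering, then $Y$ is spanned.
\end{lemma}

\begin{proof}
A general $f\in P_W$ is free by (F2). So $\Hom^s$ is smooth at $f$, and $P_W$ is an irreducible component of $\ev_0^{-1}(Y)$. Since $\ev_0$ is smooth at $f$, this component dominates $Y$. Hence $z=f(0)$ is a general point of $Y$.

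Let $T^+\subset f^*T_X$ be the sum of the summands of positive degree. The quotient $Q=f^*T_X/T^+$ is a trivial bundle. By Lemma~\ref{l:generate}, the space $T_fP_W$ generates $Q$ at a general point, and therefore at every point. Every $s\in T_fP_W$ satisfies $s(0)\in T_zY$. It follows that
\[
T_zY+T^+|_0=T_zX .
\]

The fiber $\ev_0^{-1}(z)$ is smooth at $f$. Its tangent space consists of the sections $s$ of $f^*T_X$ which vanish at $0$. Consider the morphism $\ev_0^{-1}(z)\to T_zX$ which sends a map to its derivative at $0$. Its differential at $f$ is $s\mapsto s'(0)$, and has image $T^+|_0$. So $T^+|_0$ lies in the linear span of the image of this morphism.
\end{proof}

\begin{theorem}\label{t:cover}
Suppose that \eqref{e:hyp} holds. Then every irreducible component of $M$ is covering. A component parametrizing curves of degree $d$ has dimension $n+d-3$.
\end{theorem}

\begin{proof}
The second statement follows from the first and (F2). Suppose that a component $F_0$ is not covering, and put $Y_0=\Loc(F_0)$ and $W_0=U_{F_0}$.

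\emph{Step 1: a sequence of subvarieties.} Let $Y\subsetneq X$ be irreducible. Call $Y'$ a \emph{successor} of $Y$ if $Y'\not\subset Y$ and $Y'=\Loc(\pi(W))$ for an irreducible component $W$ of $\ev^{-1}(Y)$. There are finitely many successors. Every short curve which meets $Y$ lies in $Y$ or in one of them.

Suppose that $X$ could not be reached from $Y_0$ by repeatedly passing to a successor. Then the points joined to $Y_0$ by a chain of short curves would lie in a countable union of proper subvarieties. This contradicts Lemma~\ref{l:chains}. So there are proper subvarieties $Y_0,\dots,Y_m$, with $m\ge0$, such that each $Y_j$ with $j\geq1$ is a successor of $Y_{j-1}$, and $X$ is a successor of $Y_m$. By Lemma~\ref{l:spanned}, $Y_m$ is spanned.

For $1\le j\le m$, let $W_j$ be a component of $\ev^{-1}(Y_{j-1})$ which gives rise to $Y_j$, and let $F_j=\pi(W_j)$. For $0\le j\le m$, let $d_j$ be the degree of the members of $F_j$, and let $a_j\ge1$ be the codimension of $Y_j=\Loc(F_j)$. Set $a_{-1}=1$.

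\emph{Step 2: the families $F_j$.} We claim that for $0\le j\le m$,
\begin{equation}\label{e:Fj}
\nu(F_j)\le0,\qquad \dim F_j\ge 2n-c-1-a_{j-1}.
\end{equation}
For $j=0$, (F1) gives $\dim F_0\ge n+\iota-3=2n-c-2$. It also gives $\dim W_0-\dim\ev(W_0)\ge d_0-2$, so $\nu(F_0)\le0$ by Proposition~\ref{p:upper}.

Let $j\ge1$. The component of $U$ containing $W_j$ has dimension at least $n+d_j-2$. Since $X$ is smooth,
\[
\dim W_j\ge n+d_j-2-a_{j-1}.
\]
We have $\dim\ev(W_j)\le n-a_{j-1}$, so Proposition~\ref{p:upper} again gives $\nu(F_j)\le0$. If $W_j$ were all of $U_{F_j}$, then $Y_j$ would lie in $Y_{j-1}$. Hence $\dim F_j=\dim W_j$. As $d_j\ge n+1-c$, this proves \eqref{e:Fj}.

\emph{Step 3: the codimensions.} From \eqref{e:Fj}, Lemma~\ref{l:dim}(2) and the definition of $\kappa$, we obtain
\begin{equation}\label{e:aj}
2a_j\le c-1+a_{j-1},\qquad \kappa(F_j)\ge\iota-a_{j-1}+a_j .
\end{equation}
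In particular $c\ge2a_0\ge2$. Put $b=1$ if $c=2$, and $b=c-2$ if $c\ge3$. In both cases $\lfloor(c-1+b)/2\rfloor=b$ and $a_{-1}\le b$. By induction, $a_j\le b$ for all $j$.

We also have $\iota>bc$. For $c=2$ this is Assumption~\ref{a:half}. For $c\ge3$ it holds because $\iota\ge(n-\iota)^2=(c-1)^2$. Therefore, by \eqref{e:aj},
\[
\kappa(F_m)-a_mc\ \ge\ \iota-a_{m-1}-a_m(c-1)\ \ge\ \iota-bc\ >\ 0 .
\]
Since $Y_m$ is spanned, Proposition~\ref{p:lower} gives $\nu(F_m)>0$. This contradicts \eqref{e:Fj}.
\end{proof}

\section{Two components, two marked points}\label{s:deg}

In this section we prove the following proposition. It requires only Assumption~\ref{a:half}.

\begin{proposition}\label{p:equal}
If every irreducible component of $M$ is covering, then every short curve has degree $\iota$.
\end{proposition}

\subsection{Review of boundary divisors}

All divisor classes have rational coefficients. Let $L$ be the hyperplane class on $\PP^N$. For $0<j<k$, let $\Delta_j\subset\Mbar_{0,2}(\PP^N,k)$ be the divisor of stable maps with a node separating the marked points, and with degree $j$ on the side of the first marked point. Then
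\[
\Delta_j\cong\Mbar_{0,2}(\PP^N,j)\times_{\PP^N}\Mbar_{0,2}(\PP^N,k-j),
\]
and its normal bundle is the tensor product of the two tangent lines at the node (see \cite{FP}). Thus
\begin{equation}\label{e:normal}
\Delta_j|_{\Delta_j}=-\psi_\bullet-\psi'_\bullet ,
\end{equation}
where $\psi_\bullet$ and $\psi'_\bullet$ are the cotangent line classes at the node on the two factors. We also use the relation of Lee--Pandharipande \cite[Theorem~1]{LP},
\begin{equation}\label{e:LP}
\ev_2^*L=\ev_1^*L+k\psi_1-\sum_{0<j<k}(k-j)\Delta_j .
\end{equation}
We embed $X$ in $\PP^N$ by a very ample multiple of $A$, and pull back these classes and relations to spaces of stable maps to $X$.

\subsection{The moduli space}

Assume that every component of $M$ is covering, and that some short curve has degree greater than $\iota$. Let $d$ be the smallest such degree, and put $e=\iota+d$. Then
\[
\iota<d\le n+1<2\iota .
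\]

Through a point of $X^\circ$ there pass free short curves of degrees $\iota$ and $d$. Gluing their normalizations there gives a stable map $f_0$, of some class $\beta$, such that $f_0^*T_X$ is globally generated. At any genus zero stable map with this property, the stack of stable maps is smooth over the stack of prestable curves, and the evaluation map at a marked point is smooth. So $f_0$ lies on a unique irreducible component $S$ of $\Mbar_{0,0}(X,\beta)$. This component has dimension $n+e-3$, and its general member has smooth domain. The cycle of $f_0$ is reduced, and nonreduced cycles form a closed subset of the Chow variety. Hence the general member of $S$ is birational onto its image.

The preimage of $S$ in $\Mbar_{0,2}(X,\beta)$ is irreducible, since it is flat over $S$ with irreducible general fiber. Let $Q$ be the normalization of its coarse moduli space. This is a projective variety of dimension $n+e-1$, and both evaluation maps $Q\to X$ are dominant. Exchanging the marked points defines an involution $\theta$ of $Q$.

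Because $e<3\iota$, a stable map in $Q$ has at most two noncontracted components. If it has two, their degrees lie between $\iota$ and $d$. They are then normalizations of short curves, and by the choice of $d$ their degrees are $\iota$ and $d$. By stability, both sides of a node separating the marked points have positive degree. So only two of the divisors $\Delta_j$ meet the image of $Q$. Let $D_1$ and $D_2$ be their pullbacks to $Q$, where the side of the first marked point has degree $\iota$ on $D_1$ and degree $d$ on $D_2$. These are effective $\QQ$-Cartier divisors. We write $\ev_\bullet\colon D_i\to X$ for evaluation at the separating node.

\begin{lemma}\label{l:disjoint}
The divisors $D_1$ and $D_2$ are disjoint, and $\theta$ exchanges them.
\end{lemma}

\begin{proof}
The nodes separating the marked points are linearly ordered. For a stable map in $D_1\cap D_2$, the part of the curve between two such nodes would have degree $d-\iota$. This is impossible, since $0<d-\iota<\iota$. The second statement is clear.
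\end{proof}

Let $Q\to R\to X\times X$ be the Stein factorization of $(\ev_1,\ev_2)$, and let $G$ be a general fiber of $Q\to R$. It is an irreducible normal projective variety. By Assumption~\ref{a:half},
\begin{equation}\label{e:dimG}
\dim G\ge e-n-1\ge2\iota-n\ge2 .
\end{equation}

\begin{lemma}\label{l:dominate}
Both $D_1$ and $D_2$ dominate $R$.
\end{lemma}

\begin{proof}
The involution $\theta$ covers the exchange of factors of $X\times X$, so it descends to $R$. By Lemma~\ref{l:disjoint}, it is enough to show that $G$ meets $D_1\cup D_2$. This is a form of bend-and-break.

Suppose that it does not. Then $\psi_1$ is numerically trivial on $G$, by \eqref{e:LP}. Choose an irreducible projective curve in $G$ through a general point. After a finite base change, it gives a family of stable maps $f\colon\Sigma\to X$ over a smooth projective curve. The general member has smooth domain and is birational onto its image. Only finitely many such points of $G$ can have the same image curve, so $f(\Sigma)$ is a surface and $(f^*A)^2>0$. The first marked section $\sigma$ lies in the smooth locus of $\Sigma$ and satisfies $f^*A\cdot\sigma=0$. The Hodge index theorem, on a resolution of $\Sigma$, gives $\sigma^2<0$. But $\sigma^2=-\deg\psi_1=0$.
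\end{proof}

\begin{lemma}\label{l:node}
For $i=1,2$, the map $\ev_\bullet$ is nonconstant on some irreducible component of $D_i\cap G$.
\end{lemma}

\begin{proof}
Let $D'$ be an irreducible component of $D_i$ which dominates $R$. It has codimension one in $Q$. For a general point $f$ of $D'$, the images $x$ and $y$ of the marked points lie in $X^\circ$. Each side of the separating node has exactly one noncontracted component. The image of one contains $x$, and the image of the other contains $y$. So both are free, and $f^*T_X$ is globally generated.

Near $f$, therefore, the stack of stable maps is smooth over the stack of prestable curves. The maps with two or more nodes have codimension two there. It follows that $f$ has exactly one node, and that moving the marked points along their components keeps us in $D'$. As $f$ is general, the point $z=\ev_\bullet(f)$ is different from $x$ and from $y$.

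Thus the maps with one node and with $z\ne x,y$ contain a dense open subset of $D'$. The general fiber $G$ meets this subset. Let $Z$ be an irreducible component of $D_i\cap G$ through such a point. Then $\dim Z=\dim G-1\ge1$. If $\ev_\bullet$ were constant on $Z$, a dense open subset of $Z$ would consist of pairs of two-pointed short curves lying over $(x,z)$ and $(z,y)$. There are only finitely many such pairs, by Lemma~\ref{l:dim}(1).
\end{proof}

\subsection{The comparison}

\begin{proof}[Proof of Proposition~\ref{p:equal}]
Suppose that the proposition fails, and keep the notation above. We apply \eqref{e:LP} to each side of the separating node on $D_1$, with the node as first marked point. Each side has a single noncontracted component, so the boundary terms vanish and
\[
\ev_1^*A=\ev_\bullet^*A+\iota\,\psi_\bullet,\qquad \ev_2^*A=\ev_\bullet^*A+d\,\psi_\bullet' .
\]
The same holds on $D_2$ with $\iota$ and $d$ exchanged. The maps $\ev_1$ and $\ev_2$ are constant on $G$. So \eqref{e:normal} gives
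\[
D_i|_{D_i\cap G}\equiv\Bigl(\frac1\iota+\frac1d\Bigr)\ev_\bullet^*A,\qquad i=1,2 .
\]

Let $\eta$ be an ample class on $G$ and let $s=\dim G$, so that $s\ge2$ by \eqref{e:dimG}. On each component of $D_i\cap G$, the number $\ev_\bullet^*A\cdot\eta^{s-2}$ is nonnegative. It is positive on at least one component, by Lemma~\ref{l:node}. Together with Lemma~\ref{l:disjoint}, this shows that on $G$
\[
D_1^2\cdot\eta^{s-2}>0,\qquad D_2^2\cdot\eta^{s-2}>0,\qquad D_1\cdot D_2\cdot\eta^{s-2}=0 .
\]
This contradicts the Hodge index theorem on a resolution of a general complete intersection surface in $G$.
\end{proof}

\begin{corollary}\label{c:div}
Suppose that \eqref{e:hyp} holds. Then every short curve has degree $\iota$, and the degree of every rational curve is a multiple of $\iota$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{t:cover}, Proposition~\ref{p:equal} and Lemma~\ref{l:chains}.
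\end{proof}

\section{The index}\label{s:index}

In this section we deduce the divisibility of $K_X$ from Corollary~\ref{c:div}. The following result is used only here.

\begin{theorem}[Beraldo \cite{Be}]\label{t:Be}
Let $V$ be a smooth, projective, rationally connected complex variety. Then $H_2(V,\ZZ)$ is generated by the classes of rational curves.
\end{theorem}

This is a consequence of the main theorem of \cite{Be}. That theorem states that the space of based holomorphic maps $\PP^1\to V$ becomes weakly homotopy equivalent to $\Omega^2V$ after stabilization by a suitable very free sphere $b$. We need only its effect on connected components: every element of $\pi_0(\Omega^2V)=\pi_2(V)=H_2(V,\ZZ)$ has the form $[f]-k[b]$, with $f$ holomorphic and $k\ge0$. See also Hu--Wu \cite{HW} for related work on one-cycles.

\begin{theorem}\label{t:index}
Suppose that \eqref{e:hyp} holds. Then $-K_X=\iota H$ for an ample line bundle $H$, and $r_X=\iota$. The short curves are lines with respect to $H$, and they cover $X$.
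\end{theorem}

\begin{proof}
By Kodaira vanishing and (F4),
\[
\Pic X=H^2(X,\ZZ)=\Hom(H_2(X,\ZZ),\ZZ).
\]
By Corollary~\ref{c:div} and Theorem~\ref{t:Be}, the homomorphism defined by $-K_X$ takes values in $\iota\ZZ$. So $-K_X=\iota H$ for some $H\in\Pic X$, and $\iota$ divides $r_X$. As $r_X$ divides $\iota$, the two are equal. The last statement follows from Corollary~\ref{c:div} and Theorem~\ref{t:cover}.
\end{proof}

\begin{corollary}\label{c:class}
Let $X$ be any Fano manifold of dimension $n$. If $n\ge4$, then $\iota_X=n-1$ if and only if $r_X=n-1$. If $n\ge6$, then $\iota_X=n-2$ if and only if $r_X=n-2$.
\end{corollary}

\begin{proof}
If $\iota_X=n-1$ and $n\ge4$, or if $\iota_X=n-2$ and $n\ge6$, then \eqref{e:hyp} holds and Theorem~\ref{t:index} applies. Conversely, if $r_X$ has the stated value, then $2r_X>n+1$. Since $\iota_X$ is a multiple of $r_X$ and is at most $n+1$, it equals $r_X$.
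\end{proof}

\begin{remark}
By Tian--Zong \cite{TZ}, every curve on $X$ is rationally equivalent to an integral combination of rational curves. Theorem~\ref{t:Be} may therefore be replaced by the integral Hodge conjecture for one-cycles on $X$. For Fano fourfolds this was proved by H\"oring--Voisin \cite{HV}. So the case $n=4$ of Corollary~\ref{c:class} does not depend on \cite{Be}.
\end{remark}

\section{Examples and comparisons}\label{s:ex}

In this section we spell out the first cases of Theorem~\ref{t:index} and discuss the hypothesis \eqref{e:hyp}.

\subsection{Pseudoindex at least $n-2$}

For $\iota_X=n+1$, and for $\iota_X=n\ge2$, Theorem~\ref{t:index} and \cite{KO} give back the characterizations of $\PP^n$ and of the quadric by their pseudoindex \cite{CMSB, Mi, DH}. Our arguments make no use of these characterizations.

For $\iota_X=n-1$ and $n\ge4$, Corollary~\ref{c:class} and \cite{Fu} show that $X$ is one of the following:
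\begin{itemize}
\item a hypersurface of degree $6$ in $\PP(1^n,2,3)$;
\item a hypersurface of degree $4$ in $\PP(1^{n+1},2)$;
\item a cubic hypersurface;
\item a complete intersection of two quadrics;
\item the Grassmannian $\mathrm{Gr}(2,5)\subset\PP^9$ or a linear section of it;
\item $\PP^2\times\PP^2$.
\end{itemize}
For $\iota_X=n-2$ and $n\ge6$, the list is that of \cite{Mu}. For $\iota_X=n-k$ with $k\ge2$, the hypothesis \eqref{e:hyp} reads $n\ge k(k+1)$.

\subsection{Products and blow-ups}

Both of our main statements can fail when $2\iota_X=n+1$. Let $m\geq1$.

The product $\PP^m\times\PP^{m+1}$ has dimension $2m+1$, pseudoindex $m+1$ and index one. The cases $m=1$ and $m=2$ show that the bounds on $n$ in Corollary~\ref{c:class} are sharp.

The blow-up of $\PP^{2m+1}$ along a linear subspace $\PP^{m-1}$ also has pseudoindex $m+1$. The lines in the fibers of the exceptional divisor $E$ are short. They have negative degree on $E$, so all their deformations stay in $E$. Thus the conclusion of Theorem~\ref{t:cover} fails.

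\subsection{Hypersurfaces}

Let $X\subset\PP^N$ be a smooth Fano hypersurface of degree $d\ge4$. Then Theorem~\ref{t:cover} shows that the variety of lines on $X$ has the expected dimension when $N>(d-1)(d-2)$. In this case Beheshti--Riedl \cite{BR} have proved the stronger, linear bound $N\ge2d-4$, by working with the equation of $X$.

The quadratic inequality in \eqref{e:hyp} enters our argument only in Step~3 of the proof of Theorem~\ref{t:cover}. It arises because each of the $a$ normal directions in Proposition~\ref{p:lower} costs $c$ dimensions. If Theorem~\ref{t:cover} could be proved under Assumption~\ref{a:half} alone, then Proposition~\ref{p:equal} would give $r_X=\iota_X$ in the whole range $2\iota_X\ge n+2$.

\end{document}
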